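# The Frobenius structure conjecture and the singularities of intrinsic mirrors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Frobenius structure conjecture of Gross, Hacking and Keel for every smooth projective log Calabi–Yau pair with maximal boundary. No cluster structure, torus chart or affineness is assumed. The missing step was the non-degeneracy of the trace pairing. We deduce it from a second theorem: the general Gross–Siebert mirror has canonical singularities. This second theorem also holds for maximally degenerate semistable families of Calabi–Yau manifolds.

## 1. Introduction

### 1.1 The conjecture

Let $k$ be an algebraically closed field of characteristic zero. Let $Y$ be a smooth connected projective variety, and let $D_Y\in|-K_Y|$ be a reduced normal crossings divisor with a zero-dimensional stratum. A *toric blow-up* is a sequence of blow-ups of smooth strata. Let $B(\mathbb Z)$ consist of $0$ and the positive multiples of boundary components of toric blow-ups, viewed as valuations.

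Write $k[[NE(Y)]]$ for the ring of all formal sums $\sum c_\beta q^\beta$ over effective numerical curve classes. Let $\mathsf A$ be the module of sums $\sum c_{p,\beta}\,q^\beta\vartheta_p$, with $p\in B(\mathbb Z)$, in which each $\beta$ occurs with finitely many $p$. Both are topologized by the degree of $\beta$. Let $\operatorname{Tr}$ denote the coefficient of $\vartheta_0$. For $s\ge2$ put
$$\langle\vartheta_{p_1},\dots,\vartheta_{p_s}\rangle=\sum_\beta q^{\eta_*\beta}\int_{[\mathcal M^{\log}_{0,s+1}(X,\beta;\,p_1,\dots,p_s,0)]^{\rm vir}}\operatorname{ev}_{s+1}^*[\mathrm{pt}]\;\psi_{s+1}^{s-2}.$$
Here $\eta:X\to Y$ is a toric blow-up with simple normal crossings (snc) boundary. The choice does not matter [AW].

The Frobenius structure conjecture ([GHK, arXiv v1, Conj. 0.8], [M, Conj. 1.3]) says that these invariants come from a unique ring structure on $\mathsf A$. That ring is the proposed coordinate ring of the mirror.

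### 1.2 Previous results

Mandel [M] proved the conjecture for cluster varieties. Keel and Yu [KY] proved a version with naive curve counts when $Y\setminus D_Y$ is affine and contains a dense torus. Argüz and Bousseau [AB] treated blow-ups of toric varieties along hypersurfaces in the boundary.

In general, Gross and Siebert [GS1] constructed an associative product, and Johnston [J1, J2] showed that it has the required traces. This is the existence half of the conjecture. Uniqueness, and the non-degeneracy of the two-point pairing that implies it, remained open. Recently Budur [B, Thm. 1.9] proved non-degeneracy when the boundary supports an ample divisor, assuming that his model of the mirror at $q=1$ is smooth.

Keel, White and Yu [KWY], extending [KY], proved that their non-archimedean mirrors are generically log canonical. They conjecture canonical singularities [KWY, §1]. For surfaces, the singularities of the mirror are studied in [GHK].

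### 1.3 New results

**Theorem A.** *The Frobenius structure conjecture holds for every pair $(Y,D_Y)$ as above. Precisely:*

1. *If $f\in\mathsf A$ and $\langle f,\vartheta_p\rangle=0$ for all $p$, then $f=0$.*
2. *There is a unique continuous associative $k[[NE(Y)]]$-bilinear product on $\mathsf A$ with $\operatorname{Tr}(\vartheta_{p_1}\cdots\vartheta_{p_s})=\langle\vartheta_{p_1},\dots,\vartheta_{p_s}\rangle$ for all $s\geq2$. The cases $s=2,3$ determine it. It is commutative with unit $\vartheta_0$.*
3. *If the boundary of some toric blow-up supports an effective ample divisor, the product preserves $\bigoplus_pk[NE(Y)]\vartheta_p$.*

The new assertions are (1) and the uniqueness in (2).

For the second theorem, let $X$ be smooth and connected of dimension $n$. Let $D=\sum D_i$ be an snc divisor with a zero-dimensional stratum and $K_X+D\sim0$. As in [GS2], assume that all intersections of the $D_i$ are connected. We consider two cases.

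* **Absolute case:** $X$ is projective.
* **Relative case:** $n\geq 2$, $X$ is projective with connected fibres over a smooth affine curve, $D$ is a scheme-theoretic fibre, and the other fibres are smooth. Curve classes and ampleness are then relative.

Let $N^\beta_{p_1p_2r}\in\mathbb Q$ be the Gross–Siebert structure constants. Fix an ample divisor $H$, an algebraically closed field $K$ of characteristic zero, and a character $\chi:N_1(X)\to K^*$. Let $A_{H,\chi}$ be the $t$-adic completion of $\bigoplus_pK[t]\vartheta_p$, with product
$$\vartheta_{p_1}\vartheta_{p_2}=\sum_{r,\beta}N^\beta_{p_1p_2r}\,\chi(\beta)\,t^{H\cdot\beta}\,\vartheta_r .$$

**Theorem B.** *There is a non-zero element $\Phi_H\in\mathbb Q[N_1(X)]$ with non-negative coefficients such that the following hold whenever $\Phi_H(\chi)\ne0$. In particular they hold for general $\chi$ and for $\chi=1$.*

1. *In the absolute case, $A_{H,\chi}$ is a normal Gorenstein domain with canonical singularities, and the pairing $\operatorname{Tr}(fg)$ on it is non-degenerate.*
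2. *Suppose in addition that $H=\sum h_iD_i$ with all $h_i>0$, so that the mirror family is algebraic. Then its fibre over $\chi$ is a normal affine variety with trivial canonical bundle and canonical singularities. The trace pairing of this fibre is non-degenerate.*
3. *In the relative case, the generic fibre of the mirror family $\operatorname{Proj}\bigoplus_pK[[t]]\vartheta_p$ is a normal projective variety with trivial canonical bundle and canonical singularities.*

Budur's comparison of traces does not use smoothness [B, §1]. Combined with it, Theorem B(2) at $\chi=1$ identifies his loop mirror with the Gross–Siebert mirror for these pairs, and so gives the normality he conjectures.

We do not treat orbifolds, which Mandel's formulation also allows, or compactifications with $K_X+D\not\sim0$.

### 1.4 Method

The mirror is a deformation of a Stanley–Reisner ring, and the trace is a period of its volume form. Suppose the singularities are not canonical. After reduction to positive characteristic, we show that a localized trace is then multiplicative along some stratum (§2). On the other hand, each positive-dimensional stratum of $X$ carries rational curves of minimal degree that meet its boundary in exactly two points. These give a positive structure constant (§5), which violates multiplicativity (§6). Once the singularities are canonical, a de Rham argument gives non-degeneracy (§3).

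## 2. A criterion for canonical singularities

### 2.1 Statement

Let $\Sigma$ be a fan in $\mathbb R^\mu$ whose cones are spanned by subsets of the standard basis $v_1,\dots,v_\mu$. Assume that all maximal cones have dimension $n$. For a cone $\tau$, write $i\in\tau$ if $v_i\in\tau$, and put
$$v_\tau=\sum_{i\in\tau}v_i,\qquad\Lambda_\tau=\sum_{i\in\tau}\mathbb Zv_i.$$
The Stanley–Reisner ring $K[\Sigma]$ has a basis $e^p$ indexed by the integral points of $|\Sigma|$. The product $e^pe^{p'}$ is $e^{p+p'}$ if $p,p'$ lie in a common cone, and $0$ otherwise.

Fix a cone $\rho$ such that $K[\Sigma]_\rho:=K[\Sigma][1/e^{v_\rho}]$ is Cohen–Macaulay. Let $A$ be a flat, $t$-adically complete $K[[t]]$-algebra with $A/t=K[\Sigma]_\rho$. Lifting a Noether normalization makes $A$ finite and free over
$$R=K[y_1,\dots,y_n][[t]].$$
The ring $A$ is excellent, Cohen–Macaulay and reduced. Its dualizing module is $\omega=\operatorname{Hom}_R(A,R)\,dy$. Modulo $t^b$, this is the relative dualizing module over $K[t]/t^b$.

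A **chart** for a maximal cone $\sigma\supseteq\rho$ is a $K[[t]]$-algebra map
$$\iota:A\to T_\sigma:=K[\Lambda_\sigma][[t]]$$
which modulo $t$ sends $e^p$ to $z^p$ for $p\in\sigma$, and to $0$ for $p\in|\Sigma|\setminus\sigma$. It identifies $T_\sigma$ with the completion of a localization of $A$. Hence it is flat, and it pulls $\omega$ back to $n$-forms.

Given a generator $\Omega$ of $\omega$, a chart is **adapted** if $\iota^*\Omega=\pm\,d\log z$, where $d\log z$ is the standard invariant $n$-form on the torus. We call $\Omega$ a **volume form** if every maximal cone $\sigma\supseteq\rho$ has an adapted chart.

For $\tau\subseteq\sigma$, let $\operatorname{pr}_\tau:T_\sigma\to K[\Lambda_\tau][[t]]$ delete the monomials $z^m$ with $m\notin\Lambda_\tau$. Thus $\operatorname{ct}:=\operatorname{pr}_0$ is the constant term.

**Definition 2.1.** A **witness** for a cone $\tau\supseteq\rho$ consists of an adapted chart $\iota$ for some $\sigma\supseteq\tau$, an integer $b\geq1$, and elements $g_0,\dots,g_d,f_1,f_2\in A$ such that:

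* **(W1)** $g_j\equiv e^{r_j}\bmod t$ and $\iota(g_j)\equiv z^{r_j}\bmod t^b$, where the $r_j$ lie in the relative interior $\operatorname{Int}\tau$ and generate $\Lambda_\tau$;
* **(W2)** $\operatorname{pr}_\tau\iota(f_1)\equiv0\bmod t^b$;
* **(W3)** $\operatorname{pr}_\tau\iota(f_1f_2)\not\equiv0\bmod t^b$.

**Theorem 2.2.** *If $A$ has a volume form and every non-maximal cone $\tau\supseteq\rho$ has a witness, then $A$ is normal and Gorenstein with canonical singularities.*

### 2.2 Positive characteristic

Let $F$ be a finite field of characteristic $\ell$. Let $A'$ be as above with $K$ replaced by $F$, and let $\Omega'$ generate its dualizing module. Suppose we are given a chart for each maximal cone containing $\rho$ and a witness for each non-maximal one. In this subsection the charts need only be adapted modulo $t^N$, where $N\geq1$ is at least every $b$ that occurs. So in each given chart
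$$\iota^*\Omega'=w\,d\log z,\qquad w\equiv\pm1\bmod t^N.$$

Let $C$ be the trace of Frobenius on the dualizing module. Define $\kappa:A'\to A'$ by
$$C(f\,\Omega'\wedge dt)=\kappa(f)\,\Omega'\wedge dt.$$
Then $\kappa$ is additive and $\kappa(g^\ell f)=g\kappa(f)$. The trace of Frobenius commutes with localization and completion, and on $T_\sigma$ it is the Cartier operator (see [BK, §1.3]). Therefore
$$w\,\iota(\kappa f)=C_T(w\,\iota f),\qquad\text{where}\quad C_T(c\,t^{j-1}z^m)=c^{1/\ell}\,t^{j/\ell-1}z^{m/\ell}.\tag{2.1}$$
Monomials with non-integral exponents are read as $0$.

**Proposition 2.3.** *Let $J\subseteq A'$ be an ideal with $\kappa(J)\subseteq J$ and with $\iota(J)\neq0$ in each given chart. Then $J=A'$.*

*Proof.* Suppose $J\ne A'$. Since $t$ lies in the Jacobson radical, the image $J_0$ of $J$ in $F[\Sigma]_\rho$ is a proper ideal.

*Step 1: $J_0$ is generated by monomials $e^{v_\tau}$.* The map $f\mapsto\kappa(t^{\ell-1}f)$ preserves $J$ and $tA'$. The charts are jointly injective modulo $t$. So by (2.1) it induces the map $\kappa_0(ce^p)=c^{1/\ell}e^{p/\ell}$ on $F[\Sigma]_\rho$.

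Let $f=\sum c_pe^p\in J_0$, and fix $p$ with $c_p\ne0$. Let $\tau\supseteq\rho$ be the smallest cone with $p\in\tau+\Lambda_\rho$. For $\nu\gg0$,
$$\kappa_0^\nu\big(e^{\ell^\nu v_\tau-p}f\big)=c_p^{1/\ell^\nu}e^{v_\tau}.$$
Thus $e^{v_\tau}\in J_0$. Since $e^{v_\tau}$ divides $e^p$, the claim follows.

*Step 2: localization.* We have $e^{v_\rho}\notin J_0$. Choose $\tau\supseteq\rho$ maximal with $e^{v_\tau}\notin J_0$. If $\dim\tau<n$, take its witness and put $g=\prod g_j$. If $\dim\tau=n$, take its given chart and let $g$ lift $e^{v_\tau}$. Put $L=A'[1/g]$. Both $\iota$ and $\kappa$ extend to $L$, and $\kappa(JL)\subseteq JL$.

By Step 1 and maximality, the image of $JL$ in $L/t$ is spanned by the monomials $e^p$ with $p\notin\Lambda_\tau$. Hence
$$L/(JL+tL)=F[\Lambda_\tau].\tag{2.2}$$

*Step 3: the period vanishes on $JL$.* Define $\operatorname{tr}:L\to F[[t]]$ by $\operatorname{tr}(f)=\operatorname{ct}(w\,\iota f)$. By Step 2, the ideal $\operatorname{tr}(JL)$ lies in $(t)$. By (2.1), it is stable under $C_T$. But
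$$C_T\big(t^jF[[t]]\big)=t^{\lfloor j/\ell\rfloor}F[[t]],$$
so no ideal $(t^j)$ with $j\geq1$ is stable. Therefore $\operatorname{tr}(JL)=0$.

*Step 4: contradiction.* If $\dim\tau=n$, then $\iota(L)$ is dense in $T_\tau$. Step 3 then gives $\iota(J)=0$, contrary to hypothesis.

Otherwise, use (W1) to choose, for each $m\in\Lambda_\tau$, a Laurent monomial $g^{(m)}$ in the $g_j$ with $\iota(g^{(m)})\equiv z^m\bmod t^b$. Applying (2.2) repeatedly, we obtain a finite expansion
$$f_1\equiv\sum_mc_mg^{(m)}\bmod (JL+t^bL),\qquad c_m\in F[t].$$
By Step 3 and (W2), $\pm c_m\equiv\operatorname{tr}(f_1g^{(-m)})\equiv0\bmod t^b$. So $f_1\in JL+t^bL$. Then $\operatorname{tr}(f_1f_2g^{(-m)})\equiv0\bmod t^b$ for all $m\in\Lambda_\tau$. This contradicts (W3). ∎

### 2.3 Reduction to positive characteristic

The structure constants of $A$ may have unbounded denominators, so $A$ itself need not reduce modulo any prime. We use the standard approximation method.

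**Lemma 2.4.** *Let $S\subseteq R$ be a finitely generated $\mathbb Z[y,t]$-subalgebra, and let $N\geq1$. For every sufficiently large finitely generated subring $K_0\subseteq K$, the image of $S$ in $R/t^N$ lies in $K_0[y,t]/t^N$. Moreover, for any map $K_0\to F$ to a field, the composite $S\to F[y,t]/t^N$ lifts to a $\mathbb Z[y,t]$-algebra map $S\to F[y][[t]]$.*

*Proof.* The map $K[y,t]\to R$ is regular. By Popescu's theorem [P], $S\to R$ factors through a smooth $K[y,t]$-algebra $S'$. For large $K_0$, the algebra $S'$ has a smooth model $S_0'$ over $K_0[y,t]$, and we have maps $S\to S_0'\to K_0[y,t]/t^N$. By smoothness, $S'_0\to F[y,t]/t^N$ lifts to all orders in $t$. ∎

*Proof of Theorem 2.2.* The ring $A$ is Gorenstein because $\omega$ is free. By [T] there is a resolution $\pi:W\to\operatorname{Spec}A$ which is the blow-up of an ideal $\mathfrak a$ containing a non-zero-divisor $c$. It suffices to show that $\pi_*\omega_W\to\omega$ is surjective. Normality then follows too, because this map factors through the conductor of the normalization.

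Suppose it is not surjective. By local duality, for some maximal ideal $\mathfrak n\subset R$ there is a non-zero class
$$\alpha\in\ker\big(H^{n+1}_{\mathfrak n}(A)\to H^{n+1}_{\mathfrak n}(W,\mathcal O_W)\big).$$
After translating $y$, we have $\mathfrak n=(t,y)$. The class $\alpha$ is represented by an element $h\in A\setminus\mathfrak qA$, where $\mathfrak q=(t^j,y_1^j,\dots,y_n^j)$ for some $j$.

Fix witnesses and one adapted chart for each maximal cone containing $\rho$. By flatness, $\iota(c)\ne0$ in each of these finitely many charts. Choose $N$, at least $j$ and every $b$, such that $\iota(c)\not\equiv0\bmod t^N$ in each chart.

Fix an $R$-basis of $A$. For a large finitely generated $\mathbb Z[y,t]$-subalgebra $S\subseteq R$, the $S$-span $A_S$ of this basis is a subring. Enlarge $S$ so that $\Omega$ is defined over $S$, and so that $A_S$ contains $h$, the witness elements, and generators of $\mathfrak a$ including $c$. Let $W_S$ be the blow-up of $\operatorname{Spec}A_S$ along these generators. Then $W=\varprojlim W_S$, with affine transition maps. So, after enlarging $S$ again, the class represented by $h$ already vanishes in $H^{n+1}_{(t,y)}(W_S,\mathcal O)$.

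Choose $K_0$ as in Lemma 2.4, large enough that the following finitely many data and conditions modulo $t^N$ are defined over $K_0$ and persist at all its closed points:

* the identification $A/t=K[\Sigma]_\rho$, and the fact that $\Omega$ generates $\omega$;
* the charts, their adaptedness, and (W1)–(W3);
* the conditions $h\notin\mathfrak qA$ and $\iota(c)\not\equiv0$.

Take a finite residue field $F$ of $K_0$, of characteristic $\ell$, and put
$$A'=A_S\otimes_SF[y][[t]].$$
The charts lift from $A'/t^N$ to $A'$, because the torus is smooth and affine. So we are in the situation of §2.2, and $h\notin\mathfrak qA'$.

We finish with the argument of Smith [S]. Let $W'$ be the blow-up of $\operatorname{Spec}A'$ along the images of the generators of $\mathfrak a$. It maps to $W_S$. So the class of $h$ lies in the kernel of
$$H^{n+1}_{(t,y)}(A')\to H^{n+1}_{(t,y)}(W',\mathcal O).$$
This kernel is stable under Frobenius. It is also killed by a power $c'$ of $c$. Indeed, the cone of $A'\to R\Gamma(W',\mathcal O)$ has bounded, finitely generated cohomology, which vanishes after inverting $c$. Since $\mathfrak qA'$ is generated by a regular sequence, we get
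$$c'h^{\ell^\nu}\in\mathfrak q^{[\ell^\nu]}A'\qquad\text{for all }\nu\ge0,$$
where $\mathfrak q^{[\ell^\nu]}$ is the Frobenius power.

The ideal $J=\sum_{\nu\geq0}\kappa^\nu(c'A')$ is $\kappa$-stable and contains $c'$. So $J=A'$ by Proposition 2.3. But
$$hJ=\sum_\nu\kappa^\nu\big(c'h^{\ell^\nu}A'\big)\subseteq\mathfrak qA'.$$
This contradicts $h\notin\mathfrak qA'$. ∎

## 3. Canonical singularities imply non-degeneracy

**Proposition 3.1.** *Let $A$ be as in §2.1, with a volume form $\Omega$ and an adapted chart $\iota$. Suppose $A$ is a normal domain with canonical singularities. If $f\in A$ and $\operatorname{ct}\iota(fA)=0$, then $f=0$.*

*Proof.* Suppose $f\neq0$. Replacing $f$ by a multiple, we may assume that $A[1/tf]$ is regular. By [T] there is a projective resolution $W\to\operatorname{Spec}A[1/t]$, which is an isomorphism where $f\ne0$, such that $E=\operatorname{div}_W(f)_{\rm red}$ is snc.

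We use differentials over $K((t))$ that are universal for derivations continuous on the affinoid algebra $A[1/t]$. Then $\Omega^1_W$ is locally free of rank $n$. Near a closed point it has as a basis the differentials of any regular system of parameters. Since the singularities are canonical,
$$H^0(W,\Omega^n_W)=A[1/t]\cdot\Omega.$$

We claim that
$$\Omega=fh\,\Omega+d\gamma\tag{3.1}$$
for some $h\in A[1/t]$ and some rational $(n-1)$-form $\gamma$. Consider the complexes
$$\mathcal K_j=f^j\,\Omega_W^\bullet(\log E)(-E),\qquad j\geq0.$$

First, the inclusions $\mathcal K_j\subseteq\mathcal K_0$ are quasi-isomorphisms, by the standard residue argument (compare [EV, §2]). Indeed, $\mathcal K_0/\mathcal K_j$ is filtered with quotients $\Omega^\bullet_W(\log E)(-G)|_{E_1}$, where $G$ is supported on $E$ and has multiplicity $e\ge1$ along the component $E_1$. Let $u$ be a local coordinate cutting out $E_1$. Contraction with $u\,\partial_u$ is a homotopy between $0$ and multiplication by $e$ on this quotient. So the quotient is acyclic.

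Second, for $i>0$ the modules $H^i(W,\mathcal K_0^p)$ are finitely generated and supported on $\{f=0\}$. Let $f^c$ kill all of them. Then $\mathcal K_{j+c}\to\mathcal K_j$ induces zero on the higher cohomology of each term. It therefore raises by one step the filtration of $\mathbb H^n$ by form degree, until degree $n$ is reached. Consequently the image of
$$\mathbb H^n(W,\mathcal K_{1+nc})\to\mathbb H^n(W,\mathcal K_1)$$
consists of classes of global sections of $\mathcal K_1^n=f\,\Omega^n_W$.

This map is an isomorphism by the first observation. So the class of $\Omega\in H^0(W,\mathcal K^n_0)$ in $\mathbb H^n(W,\mathcal K_0)$ equals the class of some $fh\,\Omega$. Restricting to the generic point gives (3.1).

The flat map $\iota$ is injective. It embeds $\operatorname{Frac}A$ in the field $K((z_1))\cdots((z_n))((t))$, compatibly with differentials. The functional $g\,d\log z\mapsto\operatorname{ct}(g)\in K((t))$ is defined on $n$-forms over this field, and it kills exact forms. Applying it to (3.1) gives $1=\operatorname{ct}\iota(fh)=0$, a contradiction. ∎

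## 4. The intrinsic mirror algebra

We return to $(X,D)$ as in Theorem B. Let $\Sigma\subset\mathbb R^\mu$ be the cone over the dual complex of $D=D_1+\dots+D_\mu$. Then $B(\mathbb Z)$ is the set of integral points of $|\Sigma|$. Write $\langle D_i,p\rangle$ for the $i$-th coordinate of $p$. Put
$$X_\tau=\bigcap_{i\in\tau}D_i,\qquad\partial X_\tau=\sum_{j\notin\tau}D_j\cap X_\tau,\qquad D(\beta)=\sum_i(D_i\cdot\beta)\,v_i.$$
By adjunction, $\partial X_\tau$ is anticanonical. The stratum $X_\tau$ is projective, except for $\tau=0$ in the relative case. We use the following known facts.

**(F1) The dual complex** [KX]. Every projective stratum contains a zero-dimensional stratum. The dual complex of its boundary has no reduced rational homology below the top degree. By Reisner's criterion, $K[\Sigma]_\rho$ is therefore Cohen–Macaulay whenever $X_\rho$ is projective. Assumption T of [GS2] also holds.

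**(F2) The algebra** [GS1, Thm. 1.9 and §§1, 3]. The constants $N^\beta_{p_1p_2r}$ define a commutative associative product with unit $\vartheta_0$. The terms with $\beta=0$ give the Stanley–Reisner product.

Let $r\in\operatorname{Int}\tau$, and choose any $\zeta\in X_\tau\setminus\partial X_\tau$. Then $N^\beta_{p_1p_2r}$ is the degree of the virtual class of a proper Deligne–Mumford stack $\mathcal M(\beta,\zeta)$. Its points give genus zero stable punctured maps $f:(C,x_1,x_2,x_{\rm out})\to X$ of class $\beta$, with contact orders $p_1,p_2,-r$ and with $f(x_{\rm out})=\zeta$. The point condition is imposed by a fine saturated fibre product over an evaluation space.

The virtual class is the virtual pull-back of the fundamental class of an Artin stack of pure dimension zero. The relative tangent and obstruction spaces are $H^0$ and $H^1$ of
$$f^*T_X(-\log D)(-x_{\rm out}).$$

**(F3) Contact orders** ([ACGS], [GS1, §§1, 2]). On each component $C'$ of a punctured map, each special point has an integer contact order with $D_i$. These orders sum to $D_i\cdot f_*[C']$, and they are opposite on the two branches of a node. If $f(C')\not\subset D_i$, they are the multiplicities of the divisor $f|_{C'}^*D_i$, which is supported on the special points. In particular, a negative order forces $f(C')\subset D_i$. Also
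$$N^\beta_{p_1p_2r}\neq0\quad\Longrightarrow\quad r+D(\beta)=p_1+p_2.\tag{4.1}$$

**(F4) Walls and broken lines** ([GS2, Thms. A–C], [GHS, §§2, 3]). Write $A=A_{H,\chi}$. Modulo $t^b$ there are finitely many walls. They are rational cones of dimension $n-1$, and we include among them the cones of $\Sigma$ of that dimension.

Outside a closed set of codimension at least two, $\operatorname{Spec}A/t^b$ is covered by tori $\operatorname{Spec}T_\sigma/t^b$ and by hypersurfaces
$$\{Z_+Z_-=\varphi\}\subset\mathbb A^2\times\operatorname{Spec}\,(K[t]/t^b)[\Lambda_\tau],\qquad\dim\tau=n-1,$$
where $\varphi$ is a function on the second factor. The open sets $Z_\pm\neq0$ are the tori on the two sides of $\tau$. Inside a maximal cone, adjacent tori are glued by $z^m\mapsto z^m\varphi^{\langle\lambda,m\rangle}$. Here $\lambda$ is normal to the wall between them, and the exponents of the wall function $\varphi$ are tangent to it.

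Let $Q\in\operatorname{Int}\sigma$ be *very general*, meaning that it lies on no rational hyperplane of $\Lambda_\sigma\otimes\mathbb R$. It defines a chart $\iota_Q:A\to T_\sigma$, given modulo $t^b$ by one of these tori. For $p\ne0$, the element $\iota_Q(\vartheta_p)$ is the sum of the final monomials of the broken lines for $p$ that end at $Q$.

A broken line is a piecewise straight path coming from infinity. It crosses walls transversally and changes its monomial only at crossings. Each segment carries a multiple of $t^{H\cdot\beta}z^m$, with $\beta$ effective or zero and $m\ne0$, and moves with velocity $-m$. The first segment carries $z^p$. Wall functions and parallel transport are homogeneous for the grading in (4.1), so on every segment
$$m+D(\beta)=p.\tag{4.2}$$
Since all exponents are non-zero,
$$\operatorname{Tr}=\operatorname{ct}\circ\,\iota_Q.\tag{4.3}$$

**(F5) Traces** [J2, Thm. 1.3]. In the absolute case, the coefficient of $q^\beta\vartheta_0$ in $\vartheta_{p_1}\cdots\vartheta_{p_s}$ is the descendant invariant of class $\beta$ from §1.1.

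For a cone $\rho$, let $A_\rho$ be the $t$-adic completion of $A[1/\vartheta_{v_\rho}]$.

**Lemma 4.1.** *If $X_\rho$ is projective, then $A_\rho$ has a volume form for which all charts $\iota_Q$ with $Q\in\sigma\supseteq\rho$ are adapted.*

*Proof.* A logarithmic volume form on $X$ has opposite residues at the two ends of each one-dimensional stratum. Its iterated residues therefore orient the maximal cones coherently.

On each torus take $d\log z$ with this orientation. The wall-crossing maps preserve it. On $Z_+Z_-=\varphi$, the relative dualizing sheaf is generated by
$$d\log Z_+\wedge\Omega_\tau=-d\log Z_-\wedge\Omega_\tau,$$
where $\Omega_\tau$ is the invariant form of the torus with character lattice $\Lambda_\tau$. So these forms glue to a generator outside codimension two.

By (F1), $A_\rho/t^b$ is Cohen–Macaulay, so the generator extends uniquely to a global generator. Now take the limit over $b$. ∎

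## 5. Minimal rational curves give a positive structure constant

Let $Z$ be smooth, connected and projective. Let $\partial Z\in|-K_Z|$ be a non-zero snc divisor, and let $H$ be ample. By the Miyaoka–Mori criterion, $Z$ is uniruled. Let $a$ be the least $H$-degree of a non-constant free rational curve on $Z$. For the basic facts on free curves see [Ko, II.3].

**Lemma 5.1.** *For general $\zeta\in Z\setminus\partial Z$ the following hold.*

1. *Every non-constant map $g:\mathbb P^1\to Z$ through $\zeta$ has degree at least $a$.*
2. *Suppose $g$ passes through $\zeta$, has degree $a$, and $g^{-1}(\partial Z)$ has at most two points. Then it has exactly two, and $g^*T_Z(-\log\partial Z)$ is trivial.*
3. *A map as in (2) exists.*

*Proof.* (1) A rational curve of degree at most $a$ through a general point is free.

(2) Normalize so that $g(1)=\zeta$ and $g^{-1}(\partial Z)\subseteq\{0,\infty\}$. The maps of degree $a$ with $g^{-1}(\partial Z)\subseteq\{0,\infty\}$ form finitely many schemes of finite type, one for each choice of contact orders. Their tangent vectors are sections of $g^*T_Z(-\log\partial Z)$.

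Stratify these schemes by smooth varieties and apply generic smoothness to $g\mapsto g(1)$. For general $\zeta$, it follows that global sections generate $g^*T_Z(-\log\partial Z)$ at the point $1$. The bundle has degree zero, so it is trivial. If $g^{-1}(\partial Z)$ were contained in one point $x$, then $dg$ would be a non-zero map from $T_{\mathbb P^1}(-\log x)=\mathcal O(1)$ to this trivial bundle. That is impossible.

(3) We use Mori's bend-and-break idea. Let $M$ be an irreducible component of the non-empty space of one-pointed genus zero stable maps of degree $a$ that send the marked point to $\zeta$. By (1), these maps have irreducible domain and are birational onto their images. They are also free. So $M$ is a projective variety of dimension $s-2$, where $s=-K_Z\cdot g=\partial Z\cdot g\geq2$.

For $g\in M$, the divisor $g^*\partial Z$ has degree $s$ and lies on the affine line complementary to the marked point. Placing its barycentre at the origin, write its equation as
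$$u^s+c_2u^{s-2}+\dots+c_s.$$
By (2), the $c_i$ do not all vanish. We obtain a morphism
$$M\to\mathbb P(2,3,\dots,s).$$

This morphism is finite. Suppose instead that it contracts a complete curve. Over a smooth finite cover $\Gamma$ of that curve, the support of $g^*\partial Z$ becomes a union of at least two disjoint sections. Together with the marked point, these trivialize the universal curve. The resulting map $\Gamma\times\mathbb P^1\to Z$ contracts the marked section. By the rigidity lemma it factors through $\mathbb P^1$, so $\Gamma\to M$ is constant. This is a contradiction.

Source and target both have dimension $s-2$, so the morphism is surjective. Choose $g$ over a polynomial with exactly two distinct roots. ∎

Now let $\tau\in\Sigma$ be a non-maximal cone with $Z=X_\tau$ projective. Take $a,\zeta,g$ as in Lemma 5.1, with $g(1)=\zeta$ and $g^{-1}(\partial Z)=\{0,\infty\}$. Fix an integral point $\xi\in\operatorname{Int}\tau$. For an integer $N\gg0$, put
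$$p_1=N\xi+\sum_{j\notin\tau}\operatorname{ord}_0(g^*D_j)\,v_j,\qquad p_2=N\xi+\sum_{j\notin\tau}\operatorname{ord}_\infty(g^*D_j)\,v_j,$$
$$r=2N\xi-\sum_{i\in\tau}(D_i\cdot g)\,v_i.$$
Then $p_1,p_2\in B(\mathbb Z)\setminus\tau$ and $r\in\operatorname{Int}\tau$.

**Proposition 5.2.** *For $N\gg0$, the constant $N^\beta_{p_1p_2r}$ is zero if $H\cdot\beta<a$, non-negative if $H\cdot\beta=a$, and positive if $\beta=[g]$.*

*Proof.* Let $f:C\to X$ come from a point of $\mathcal M(\beta,\zeta)$ with $H\cdot\beta\le a$. Consider the chain of components joining $x_{\rm out}$ to $x_1$.

*The chain maps into $Z$.* Let $C'$ be a component of the chain. Let $x\in C'$ be $x_{\rm out}$, or the node leading to $x_{\rm out}$. Let $\beta'$ be the class of the part of $C$ that contains $C'$ after cutting at $x$. That part contains $x_1$. By (F3), for $i\in\tau$ the contact order of $C'$ with $D_i$ at $x$ is at most
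$$D_i\cdot\beta'-N\langle D_i,\xi\rangle .$$
There are only finitely many effective classes $\beta'$ of degree at most $a$. So this number is negative for $N\gg0$, uniformly in $f$. Hence $f(C')\subset Z$.

*The domain is smooth.* The points $f(x_1)$ and $f(x_2)$ lie on divisors $D_j$ with $j\notin\tau$, so they differ from $\zeta$. The chain therefore has a first non-contracted component $C'$, and this component passes through $\zeta$. By Lemma 5.1(1), $H\cdot\beta=a$ and all other components of $C$ are contracted. This proves the first assertion.

By stability, a contracted tree attached to $C'$ contains at least two marked points. These can only be $x_1$ and $x_2$. But then $C'$ meets $\partial Z$ at a single point, by (F3). This contradicts Lemma 5.1(2). So $C=C'$ and $f^{-1}(\partial Z)=\{x_1,x_2\}$.

*There are no obstructions.* We have an exact sequence
$$0\to\mathcal O_Z^{\oplus\dim\tau}\to T_X(-\log D)|_Z\to T_Z(-\log\partial Z)\to0.$$
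With Lemma 5.1(2), it shows that $f^*T_X(-\log D)$ is trivial. So the relative tangent and obstruction spaces in (F2) vanish at every point. The virtual class is thus the fundamental class of a proper zero-dimensional Deligne–Mumford stack. Its degree is non-negative, and is positive if the stack is non-empty.

*The stack is non-empty for $\beta=[g]$.* Take $(x_1,x_2,x_{\rm out})=(0,\infty,1)$. Work over the log point whose monoid is free on the indices $i\in\tau$. Since $D$ is snc, a punctured lift of $g$ is given by two pieces of data for each $i$:

* a section of the ghost sheaf, specified by its generic value and its three contact orders;
* an isomorphism between the associated line bundle with section and the pull-back of $\mathcal O(D_i)$ with its canonical section.

Use the contact orders prescribed by $p_1,p_2,-r$. For $i\notin\tau$ take generic value $0$. The two line bundles with section then define the same divisor. For $i\in\tau$ take the $i$-th generator. Then both sections vanish, and both bundles have degree $D_i\cdot g$. So the required isomorphisms exist.

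This lift is basic, and the evaluation map is strict at it. It therefore gives a point of the fibre product $\mathcal M([g],\zeta)$. ∎

Define
$$\Phi_\tau=\sum_{H\cdot\beta=a}N^\beta_{p_1p_2r}\,q^\beta.$$
This element is non-zero and has non-negative coefficients. By Proposition 5.2,
$$\text{the coefficient of }\vartheta_r\text{ in }\vartheta_{p_1}\vartheta_{p_2}\text{ is }\ \Phi_\tau(\chi)\,t^a\bmod t^{a+1}.\tag{5.1}$$

## 6. Construction of witnesses

**Proposition 6.1.** *Let $\tau$ be non-maximal with $X_\tau$ projective. One can choose $\xi$ and $N$, independently of $\chi$, with the following property. If $\Phi_\tau(\chi)\ne0$, then $\tau$ has a witness in $A_\rho$ for every $\rho\subseteq\tau$ with $X_\rho$ projective.*

*Proof.* We take $b=a+1$, $f_1=\vartheta_{p_1}$ and $f_2=\vartheta_{p_2}$. All computations are modulo $t^b$.

If $\tau=0$, take any chart $\iota_Q$ and $g_0=1$. Then (W1) is trivial, and (W2) and (W3) follow from (4.3) and (5.1).

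Suppose $\tau\ne0$. There are finitely many walls in degrees at most $a$. Choose $\xi$ outside the linear span of every such wall whose span does not contain $\tau$. Choose an open convex cone $U\subset\mathbb R^\mu$ that contains $\xi$ and is disjoint from these spans. We also require the coordinates $i\in\tau$ to be positive on $U$. Thus every wall meeting $U$ has span containing $\tau$.

Choose a maximal cone $\sigma\supset\tau$ and a very general point $Q\in U\cap\operatorname{Int}\sigma$. Put $\iota=\iota_Q$.

*Claim. For $m\in U\cap\Lambda_\tau$ and $p\in B(\mathbb Z)$, the coefficient of $z^m$ in $\iota(\vartheta_p)$ is $\delta_{pm}$.*

The ray $Q+\mathbb R_{\ge0}m$ lies in $U\cap\operatorname{Int}\sigma$. If it met a wall, the span of that wall would contain $m$, and hence $Q$. This is impossible because $Q$ is very general. So a broken line ending at $Q$ with final exponent $m$, traced backwards, meets no wall. It is therefore the straight broken line for $p=m$. This proves the claim.

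Let the $r_j$ be the points $N\xi$ and $N\xi+v_i$ for $i\in\tau$. They generate $\Lambda_\tau$. Put $g_j=\vartheta_{r_j}$.

By (4.2), every exponent on a broken line for $p_1$ or for some $r_j$ differs from $N\xi$ by an element of a finite set independent of $N$. Take $N$ so large that all these exponents lie in $U$, that $r\in U$, and that Proposition 5.2 applies.

*(W1).* A broken line for $r_j$ ending at $Q$ has all its exponents in $U$. Tracing it backwards from $Q$, we see that it stays in $U$. Its first segment is parallel to $\tau$, so it cannot cross transversally any wall that meets $U$. Hence the line is straight, and $\iota(g_j)\equiv z^{r_j}$.

*(W2).* Every exponent of $\iota(\vartheta_{p_1})$ lies in $U$. Since $p_1\notin\Lambda_\tau$, the claim shows that none lies in $\Lambda_\tau$.

*(W3).* By the claim, the coefficient of $z^r$ in $\iota(\vartheta_{p_1}\vartheta_{p_2})$ equals the coefficient of $\vartheta_r$ in $\vartheta_{p_1}\vartheta_{p_2}$. By (5.1) this is $\Phi_\tau(\chi)t^a\not\equiv0$. ∎

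## 7. Proofs of the main theorems

### Proof of Theorem B

Let $\Phi_H=\prod\Phi_\tau$, where the product runs over the non-maximal cones with $X_\tau$ projective. Suppose $\Phi_H(\chi)\neq0$. By Lemma 4.1, Proposition 6.1 and Theorem 2.2, the ring $A_\rho$ is normal, Gorenstein and canonical whenever $X_\rho$ is projective. For excellent local rings, these properties can be checked after completion.

(1) Take $\rho=0$. The scheme $\operatorname{Spec}A$ is connected, because $\operatorname{Spec}K[\Sigma]$ is. So $A$ is a domain. Non-degeneracy follows from Proposition 3.1 and (4.3).

(2) By (4.1), a non-zero structure constant satisfies
$$H\cdot\beta+\langle H,r\rangle=\langle H,p_1+p_2\rangle.\tag{7.1}$$
So products of theta functions are finite sums. The subring $A^{\rm pol}=\bigoplus K[t]\vartheta_p$ of $A$ is a finitely generated, positively graded domain, with $\deg t=1$ and $\deg\vartheta_p=\langle H,p\rangle$.

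At the vertex it has the same completed local ring as $A$. The locus where it fails to be normal, Gorenstein and canonical is closed and $\mathbb G_m$-stable, and it misses the vertex. So this locus is empty. The canonical module is free because the ring is graded Gorenstein.

Let $A_\chi$ be the coordinate ring of the fibre over $\chi$. The rule $\vartheta_p\mapsto t^{\langle H,p\rangle}\vartheta_p$ gives a trace-preserving isomorphism
$$A^{\rm pol}[1/t]\cong A_\chi[t^{\pm1}].$$
The geometric assertions follow. An element in the radical of the pairing on $A_\chi$, multiplied by a power of $t$, lies in the radical of the pairing on $A$. It is therefore zero by (1).

(3) Here $D\cdot\beta=0$ for all $\beta$. So $\bigoplus K[[t]]\vartheta_p$ is a graded ring with $\deg\vartheta_p=\langle D,p\rangle$. By Nakayama's lemma it is generated by the degree one elements $\vartheta_{v_i}$. Its Proj $\check X$ is flat and projective over $K[[t]]$.

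Let $U_i=\{\vartheta_{v_i}\neq0\}\subset\check X$. For $\rho=\mathbb R_{\geq0}v_i$, the ring $A_\rho$ is the $t$-adic completion of $\mathcal O(U_i)[\vartheta_{v_i}^{\pm1}]$. So $\check X$ is normal, Gorenstein and canonical along $t=0$. By properness, it is so everywhere.

The forms of Lemma 4.1 agree on overlaps and have degree zero. Contracting with the Euler vector field trivializes the relative dualizing sheaf of $\check X$, compatibly to all orders in $t$. By the theorem on formal functions, that sheaf is trivial. Finally, the central fibre is reduced and connected, so the generic fibre is geometrically connected. ∎

### Proof of Theorem A

Choose a toric blow-up $\eta:X\to Y$ whose boundary $D$ is snc with connected intersections. Let $E_1,\dots,E_e$ be the exceptional prime divisors. They are components of $D$, and
$$N_1(X)\to N_1(Y)\oplus\mathbb Z^e,\qquad\delta\mapsto\big(\eta_*\delta,(E_j\cdot\delta)_j\big)$$
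is an isomorphism. Choose an ample divisor $H=\eta^*H_Y-\sum\epsilon_jE_j$, with $H_Y$ ample and all $\epsilon_j>0$.

*Existence.* Define
$$\vartheta_{p_1}\vartheta_{p_2}=\sum_{r,\delta}N^\delta_{p_1p_2r}\,q^{\eta_*\delta}\,\vartheta_r.$$
Fix $\eta_*\delta$. Pairing (4.1) with $\eta^*D_Y$, which has support $D$, leaves finitely many possible $r$. Each $r$ then determines $\delta$, again by (4.1). So the formula defines a continuous product on $\mathsf A$.

Let $K$ be an algebraic closure of the fraction field of $k[N_1(X)]$, and let $\chi$ be the tautological character. Then $\Phi_H(\chi)\ne0$. For $\beta\in N_1(Y)$ and $p\in B(\mathbb Z)$, let $\beta[p]\in N_1(X)$ be the class with
$$\eta_*\beta[p]=\beta,\qquad E_j\cdot\beta[p]=-\langle E_j,p\rangle .$$
We have $H\cdot\beta[p]\ge H_Y\cdot\beta$. So there is a continuous map
$$\Psi:\mathsf A\to A_{H,\chi},\qquad q^\beta\vartheta_p\mapsto\chi(\beta[p])\,t^{H\cdot\beta[p]}\,\vartheta_p.$$

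The map $\Psi$ is injective, because the values of $\chi$ are linearly independent over $k$. It commutes with $\operatorname{Tr}$. It is multiplicative, because (4.1) gives
$$\beta_1[p_1]+\beta_2[p_2]+\delta=(\beta_1+\beta_2+\eta_*\delta)[r]$$
whenever $N^\delta_{p_1p_2r}\ne0$. So the product on $\mathsf A$ is associative and commutative with unit $\vartheta_0$. It has the required traces by (F5).

*Non-degeneracy.* Suppose $\langle f,\vartheta_p\rangle=0$ for all $p$. Each $\Psi(\vartheta_p)$ is a non-zero $K[[t]]$-multiple of $\vartheta_p$. Hence $\operatorname{Tr}(\Psi(f)\vartheta_p)=0$ for all $p$. By continuity and Theorem B(1), $\Psi(f)=0$. So $f=0$.

*Uniqueness.* Let $*$ be another continuous bilinear product with the correct traces for $s=2,3$. The case $s=2$ gives $\operatorname{Tr}(f*g)=\langle f,g\rangle$ for all $f,g$. The case $s=3$ then gives
$$\langle\vartheta_{p_1}*\vartheta_{p_2},\vartheta_p\rangle=\langle\vartheta_{p_1},\vartheta_{p_2},\vartheta_p\rangle=\langle\vartheta_{p_1}\vartheta_{p_2},\vartheta_p\rangle$$
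for all $p$. By non-degeneracy the two products agree. In particular the product is independent of $X$.

*Polynomiality.* Under the hypothesis of (3), we may choose $X$ to carry an ample divisor $\sum h_iD_i$ with all $h_i>0$. Equation (7.1) for this divisor leaves only finitely many terms in each product. ∎
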